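\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\Sg{{\Sigma}}
\def\sg{{\sigma}}
\def\ep{{\epsilon}}
\def\Spec{{\rm Spec}}
\def\im{{\rm im}\,}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\hb{\hfill\vrule height0.18cm width0.14cm $\,$}

\title{Omitted indices and closed characteristics on degenerate star-shaped hypersurfaces in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $\Sg\subset\R^{2n}$ be a compact star-shaped hypersurface. We prove that if a single integer $h\ge 0$
lies in the symmetric index interval of no closed characteristic, then $\Sg$ carries at least $\min\{h+1,n\}$
geometrically distinct closed characteristics. No non-degeneracy, convexity or mean index condition is imposed,
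and indices below $h$ are allowed. If the total number is finite, these closed characteristics can be chosen
with pairwise incommensurable periods, and all but at most one of them are non-hyperbolic. The proof rests on a
resonance identity valid on every compact star-shaped hypersurface with finitely many closed characteristics:
the Morse type numbers satisfy $M_j\le M_{j+2}$ for all $j$, with equality for $j\ge n$, and $M_{n+1}=M_n+1$.}
\end{abstract}

\section{Introduction and main results}

Throughout, $n\ge2$ and $\Sg\subset\R^{2n}$ is a compact $C^3$ hypersurface which meets every ray from the origin
once and transversally. Write $N_\Sg(y)$ for the normal vector with $N_\Sg(y)\cdot y=1$, and $J$ for the standard
complex structure. A {\it closed characteristic} $(\tau,y)$ is a solution on $\Sg$ of
\begin{equation}\label{1.1}
\dot y=JN_\Sg(y),\qquad y(\tau)=y(0),\qquad \tau>0 .
\end{equation}
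It is {\it prime} when $\tau$ is its least period, and $y^m$ stands for the iterate $(m\tau,y)$. Closed
characteristics are {\it geometrically distinct} when their images differ. The multiplicity conjecture predicts at
least $n$ geometrically distinct closed characteristics on every such $\Sg$ (cf. \cite{Eke}, \cite{CGG1}).

One closed characteristic always exists by the theorem of P. Rabinowitz \cite{Rab} of 1978. The conjecture is known
under pinching conditions \cite{BLMR}, and for $n=2$ by D. Cristofaro-Gardiner and M. Hutchings \cite{CGH}. For
non-degenerate hypersurfaces, Y. Long and C. Zhu \cite{LoZ} proved it in 2002 in the convex case. H. Duan, H. Liu,
Y. Long and W. Wang \cite{DLLW1} found in 2015 that convexity can be replaced by the omission of a few index values.
Besides non-degeneracy and positive mean indices, they assume only that no closed characteristic has Conley--Zehnder
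index $0$ when $n$ is even, or $0,\pm1$ when $n$ is odd. Further results in the non-degenerate case are in
\cite{GGM}, \cite{DLLW2} and \cite{FaZ}.

Much less is known when degenerate closed characteristics are allowed. For convex or dynamically convex $\Sg$ the
lower bound stayed near $n/2$ for two decades (cf. \cite{LoZ}, \cite{GiG}), until E. \c{C}ineli, V. Ginzburg and
B. G\"urel \cite{CGG1} reached $n$ in 2024. Their hypothesis is dynamical convexity, that is, the lower bound $n+1$ on
all indices. The purpose of this paper is to show that the omission of one index value forces many closed
characteristics in the degenerate case too.

Let $(\tau,y)$ be prime. Trivialize the contact structure of $\Sg$ over a disc bounded by $y$. The linearized flow on
the contact hyperplanes is then a path in ${\rm Sp}(2n-2)$ ending at the Poincar\'e matrix $P$. Let $\mu(y^m)$ be the
Maslov-type index \cite{Lon} of the $m$-th iterate of this path, which is the lower Conley--Zehnder index of $y^m$.
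Let $\hat i(y)=\lim\mu(y^m)/m$ be the mean index and $\nu(y^m)=\dim\ker(P^m-I)$. The {\it index interval} of $y^m$ is
$[\mu(y^m),\mu(y^m)+\nu(y^m)]$. In terms of the splitting numbers $S^\pm_P$ of \cite{Lon}, put
\begin{equation}\label{1.2}
s(y^m)=S^+_P(1)+\sum_{0<\theta<2\pi,\ m\theta\in2\pi\Z}S^-_P(e^{\sqrt{-1}\theta}),\qquad
\mu_0(y^m)=\mu(y^m)+s(y^m).
\end{equation}
Since $0\le s(y^m)\le\nu(y^m)$, the integer $\mu_0(y^m)$ belongs to the index interval.

\medskip

{\bf Definition 1.1.} {\it The {\rm symmetric index interval} $I(y^m)$ is the smallest interval with centre
$\mu_0(y^m)$ which contains the index interval of $y^m$. We say that $\Sg$ {\rm omits} an integer $h$ if
$h\notin I(y^m)$ for every prime closed characteristic $y$ and every $m\in\N$.}

\medskip

The two intervals coincide when $P^m$ has no non-trivial Jordan block with eigenvalue $1$. For a non-degenerate
iterate both consist of the Conley--Zehnder index alone.

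\medskip

{\bf Theorem 1.2.} {\it If $\Sg$ omits an integer $h\ge0$, then it carries at least $\min\{h+1,n\}$ geometrically
distinct closed characteristics. If it carries only finitely many, then there are $\min\{h+1,n\}$ prime ones
$(\tau_i,y_i)$ such that
$$ \tau_i/\tau_k\notin\Q,\qquad \hat i(y_i)/\tau_i=\hat i(y_k)/\tau_k>0\qquad\text{for }i\ne k. $$
All but at most one of these have irrational mean index, and so are non-hyperbolic. When $h\ge n$, the same
conclusions hold if $h$ merely lies in no index interval.}

\medskip

The second theorem has no hypothesis on indices. Suppose that there are finitely many prime closed characteristics.
Grade the rational $S^1$-critical module of $y^m$ so that a non-degenerate iterate can contribute only in the degree
$\mu(y^m)$, and let $k_e(y^m)$ be its dimension in degree $\mu_0(y^m)+e$. The definition is recalled in Lemma 2.2.
Call $y^m$ {\it visible} if some $k_e(y^m)$ is non-zero, and call $\hat i(y)/\tau$ the {\it slope} of $y$ and of its
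iterates. The Morse type numbers are
\begin{equation}\label{1.3}
M_j^\sg=\sum_{y^m\text{ of slope }\sg}k_{j-\mu_0(y^m)}(y^m),\qquad M_j=\sum_\sg M_j^\sg .
\end{equation}

{\bf Theorem 1.3.} {\it Suppose that $\Sg$ carries finitely many geometrically distinct closed characteristics. Then
every visible iterate has positive mean index. For every slope $\sg$,
\begin{equation}\label{1.4}
M^\sg_j\le M^\sg_{j+2}\quad\text{for all }j\in\Z,\qquad M^\sg_j=M^\sg_{j+2}\quad\text{for all }j\ge n.
\end{equation}
Moreover $M_{n+1}=M_n+1$.}

\medskip

{\bf Remark 1.4.} (i) On a dynamically convex hypersurface no index interval contains $n$. So Theorem 1.2 contains
the lower bound in Theorem A of \cite{CGG1}. Irrational ellipsoids show that the bound $n$, obtained for $h\ge n-1$,
is sharp. For smaller $h$ the bound does not depend on the dimension.

(ii) The resonance identity of C. Viterbo \cite{Vit}, proved in the degenerate case by H. Liu, Y. Long and W. Wang
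\cite{LLW}, says that the mean value of $(-1)^{j-n-1}M_j$ is $1/2$. Theorem 1.3 replaces this average by an identity
in each degree. For non-degenerate $\Sg$, negative mean indices were excluded in \cite{CGG2}.

(iii) These results fall short of the multiplicity conjecture. They give no new lower bound for a hypersurface whose
index intervals cover all non-negative integers. For non-degenerate hypersurfaces satisfying the hypotheses of
\cite{DLLW1}, the bound $n$ of that paper is better than the one obtained here from $h=0$ or $1$.

(iv) The proof starts from an idea of \cite{CGG1}, which follows E. Shelukhin \cite{She}. A uniform bound on the life
span of homology classes (cf. \cite{GiS}) and the Smith inequality produce long intervals of periods on which the
filtered homology has maximal dimension; see also \cite{CGG2}. We use the case of equality in the Smith inequality on
these intervals. A use of the equality case, for the group $O(2)$ and closed geodesics, appears in \cite{OAI}. Here
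equality makes the circle act trivially on homology, so that crossing a critical level can only raise the degrees of
some classes by two. We then place a common index jump (cf. \cite{LoZ}, \cite{DLW}, \cite{GiG}) inside such an
interval. Everything takes place in finite dimensions, and no Floer theory is needed.

\medskip

Below, $\N$ is the set of positive integers, $E(a)$ is the least integer not less than $a$, and $\{a\}$ is the
fractional part of $a$. We put $S^1=\R/\Z$, and $\Z_m$ is its subgroup of order $m$. The $L^2$ product and norm are
$\<\cdot,\cdot\>$ and $\|\cdot\|$, and $\F_p$ is the field with $p$ elements. On the homology of an $S^1$-space or
pair, $\Delta$ denotes the operator of degree one given by the action of the fundamental class of $S^1$.

\section{A finite dimensional variational structure for closed characteristics}

Both theorems need proof only under the following condition, which we assume from now on.

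\medskip

{\bf (F)} {\it The geometrically distinct prime closed characteristics on $\Sg$ are $(\tau_i,y_i)$, $1\le i\le q$.}

\medskip

Let $P_i$ be their Poincar\'e matrices. Fix an even $D\in\N$ such that $\omega^D=1$ for every root of unity $\omega$
which is an eigenvalue of some $P_i$. Put $\tau_*=\min\tau_i$ and $\Spec=\{m\tau_i\mid m\in\N,\ 1\le i\le q\}$. A
number $t>0$ is {\it regular} if $t\notin\Spec$.

Let $H$ be positively homogeneous of degree two and equal to $1/2$ on $\Sg$. Then $H'=N_\Sg$ on $\Sg$. Choose
$\lambda>0$ and $\Lambda\ge1$ such that $H(z)\ge\lambda|z|^2/2$ and $H'$ is $\Lambda$-Lipschitz. The operator
$L=-J\,d/ds$ on loops $S^1\to\R^{2n}$ has the eigenvalues $2\pi k$, $k\in\Z$, with eigenspaces
$W_k=\{e^{2\pi kJs}\xi\mid\xi\in\R^{2n}\}$. For $N\in\N$ let $\Pi$ be the orthogonal projection onto
$E_N=\bigoplus_{|k|\le N}W_k$. For a measurable function $\rho$ on $S^1$ with $0\le\rho\le2\pi N/\Lambda$, define
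$$ A_\rho(z)=\frac12\<Lz,z\>-\int_0^1\rho(s)H(z(s))\,ds,\qquad z\in H^{1/2}(S^1,\R^{2n}). $$

We apply the saddle point reduction of H. Amann and E. Zehnder \cite{AmZ}. For $v\in E_N$ the function
$A_\rho(v+w^++w^-)$ is strongly convex in $w^+\in\bigoplus_{k>N}W_k$ and strongly concave in
$w^-\in\bigoplus_{k<-N}W_k$. Its saddle point $w_\rho(v)$ is the fixed point of the $L^2$-contraction
$w\mapsto L^{-1}(I-\Pi)(\rho H'(v+w))$. Put
\begin{equation}\label{2.1}
a_\rho(v)=A_\rho(v+w_\rho(v))=\min_{w^+}\max_{w^-}A_\rho(v+w^++w^-).
\end{equation}
This function is positively homogeneous of degree two, and non-increasing in $\rho$. Its gradient
$Lv-\Pi(\rho H'(v+w_\rho(v)))$ is locally Lipschitz in $(\rho,v)\in L^\infty\times E_N$. Its critical points
correspond to the $1$-periodic solutions of $\dot z=\rho JH'(z)$. Hence it has no non-zero critical point if
$\int\rho$ is regular. In this case Euler's identity shows that $0$ is a regular value of $a_\rho$ on the unit sphere,
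so
$$ Y(\rho,N)=\{v\in E_N\mid\|v\|=1,\ a_\rho(v)\le0\} $$
is a compact manifold with boundary. It moves by an isotopy of the sphere when $\rho$ varies continuously with
$\int\rho$ regular.

Call $(t,N)$ {\it admissible} if $0<t<\pi N/\Lambda$. For the constant function $\rho=t$, the set $Y(t,N)$ is
invariant under translation of the loop parameter and increases with $t$. For a field $\F$ and regular $t$, put
$$ X_j(t,N)=\widetilde H_{j+e_N}(Y(t,N);\F),\qquad e_N=n(2N+1)-1. $$

{\bf Lemma 2.1.} {\it There is $c>0$, depending only on $\Sg$, such that the following hold for every field and all
admissible pairs.

{\rm (i)} If $t<\tau_*$, then $X_*(t,N)$ is one-dimensional and lies in degree $n$.

{\rm (ii)} If $t,t'$ are regular and $t'-t\ge c$, then the map $X_*(t,N)\to X_*(t',N)$ is zero.}

\medskip

{\bf Proof.} (i) We may assume $t\Lambda<2\pi$. Deform $H$ linearly to $|z|^2/2$. The gradients remain
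$\Lambda$-Lipschitz, so by Yorke's inequality \cite{Yor} no non-zero $t$-periodic solution appears. At the end
$a_t(v)=\frac12\<(L-t)v,v\>$. Then $Y(t,N)$ retracts onto the unit sphere of $\bigoplus_{-N\le k\le0}W_k$, whose
dimension is $n+e_N$.

(ii) Fix a smooth loop $b$ supported in $U=[1/2,1]$ with $\beta=\<Lb,b\>>0$. Put $c=\|Lb\|^2/(\lambda\beta)$ and
$$ \rho=2t\,{\bf 1}_{[0,1/2]},\qquad \rho'=\rho+2(t'-t)\,{\bf 1}_U . $$
The linear homotopies from $t$ to $\rho$ and from $t'$ to $\rho'$ preserve both integrals and the order. So it
suffices to show that the inclusion $Y(\rho,N)\subset Y(\rho',N)$ is null-homotopic. For any loop $z$ and $x=z+ub$
with $u\in[0,1]$, we have
$$ A_{\rho'}(x)-A_\rho(z)\le u\<Lb,x\>-\frac{\beta u^2}{2}-c\lambda\int_U|x|^2\le-\frac{\beta u^2}{4}, $$
because $Lb$ is supported in $U$. By (\ref{2.1}), $a_{\rho'}(v+u\Pi b)\le a_\rho(v)-\beta u^2/4$ for all $v\in E_N$.
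Thus for $v\in Y(\rho,N)$ and $0<u\le1$, the function $a_{\rho'}$ is negative at $(1-u)v+u\Pi b$. In particular this
vector is non-zero. Normalizing it gives the null-homotopy. \hb

\medskip

For $\tau\in\Spec$, write $\tau^\pm$ for nearby regular values on either side of $\tau$, and put
$$ R_j(\tau)=H_{j+e_N}(Y(\tau^+,N),Y(\tau^-,N);\F). $$
The next lemma is the theory of D. Gromoll and W. Meyer \cite{GrM} in the present model. Its counterpart for the dual
action functional is in \cite{LLW}.

\medskip

{\bf Lemma 2.2.} {\it There are constants $B$ and $p_0$, independent of $N$, with the following properties.

{\rm (i)} The number $k_e(y_i^m)$ depends only on $e$, $i$ and $\gcd(m,D)$. It vanishes unless $\mu_0(y_i^m)+e$ lies
in the index interval of $y_i^m$.

{\rm (ii)} Over every field, $R_*(\tau)$ has dimension at most $B$ and Euler characteristic zero.

{\rm (iii)} Let $\F=\F_p$ with $p>p_0$, and suppose that $p\nmid m$ whenever $m\tau_i=\tau$. Put
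$$ C_j(\tau)=\sum_{m\tau_i=\tau}k_{j-\mu_0(y_i^m)}(y_i^m). $$
Then $\dim R_j(\tau)=C_j(\tau)+C_{j-1}(\tau)$. On $R_*(\tau)$ we have $\ker\Delta=\im\Delta$, and this subspace has
dimension $C_{j-1}(\tau)$ in degree $j$.}

\medskip

{\bf Proof.} For $v\ne0$ we have $\partial_ta_t(v)=-\int H(v+w_t(v))<0$. So the equation $a_t(v)=0$ defines a function
$t=f_N(v)\in(0,\pi N/\Lambda)$ on an open cone in $E_N$. It is invariant under dilations and under $S^1$, and
$Y(t',N)\setminus Y(t,N)$ is the part of the unit sphere where $t<f_N\le t'$. Its critical set on the sphere at level
$\tau$ consists of one circle for each iterate $y^m$ of period $\tau$, with isotropy group $\Z_m$. The corresponding
loops avoid the origin, so the implicit function theorem in $H^1$ shows that $f_N$ is $C^3$ near these circles.

Let $v$ be a point of such a circle, and let $V$ be a $\Z_m$-invariant slice at $v$ for the dilations and the
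$S^1$-action. The Hessian of $f_N$ at $v$ is a positive multiple of that of $a_\tau$. The linearized flow of $H$ acts
trivially in the frame $(y,\dot y)$, whose symplectic complement is the contact hyperplane. So its Maslov-type index is
$\mu(y^m)-1$ and its nullity is $\nu(y^m)+2$. The Morse index of the reduced function is $\frac12\dim E_N$ plus the
Maslov-type index, and the nullities agree (Theorem 6.1.1 of \cite{Lon}). The equivariant splitting lemma therefore
gives
$$ f_N|_V=\tau-|\xi|^2+|\eta|^2+g(\zeta),\qquad \dim\xi=e_N+\mu(y^m),\quad\dim\zeta=\nu(y^m), $$
where $g$ has an isolated critical point at $0$. Put $V^-=V\cap\{f_N\le\tau\}$ and
$$ \Gamma_j(y^m;\F)=H_{j+e_N}(V^-,V^-\setminus\{v\};\F),\qquad
k_e(y^m)=\dim\Gamma_{\mu_0(y^m)+e}(y^m;\Q)^{\Z_m}. $$
The module $\Gamma_j$ is the critical group of $g$ in degree $j-\mu(y^m)$, twisted by the orientation character of
the $\xi$-space. This proves the vanishing statement in (i).

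These modules do not depend on $N$. Indeed, for $N'>N$ the function $f_{N'}(v+v')$ has a non-degenerate critical point
in the variable $v'\in E_{N'}\ominus E_N$, with critical value $f_N(v)$. Its negative space is isomorphic to the
complex representation $\bigoplus_{-N'\le k<-N}W_k$, whose real dimension is $e_{N'}-e_N$.

Now take $N$ divisible by $m$, and write $m=km'$ with $m'=\gcd(m,D)$. Since $A_t(z(k\,\cdot))=kA_{t/k}(z)$, the fixed
space of $\Z_k$ in $E_N$ is a copy of $E_{N/k}$ on which $f_N=kf_{N/k}$. Since $\nu(y^m)=\nu(y^{m'})$, this space
contains the $\zeta$-space. Hence $g$ is $k$ times the corresponding germ for $y^{m'}$, and $\Z_m$ acts on the
$\zeta$-space through $\Z_{m'}$. The fixed space of $\Z_m$ in the $\xi$-space has dimension $e_{N/m}+\mu(y)$. So the
generator acts on the orientation of the $\xi$-space by $(-1)^{\mu(y^m)-\mu(y)}$. By (\ref{3.1}) below, this sign
depends only on the parity of $m$. As $D$ is even and $s(y^m)=s(y^{m'})$, part (i) follows.

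Up to scaling, only finitely many germs $g$ occur, and their integral critical groups are finitely generated. Hence
$\dim\Gamma_*$ is bounded independently of $m$ and $\F$. Also, for large $p\nmid m$, the invariant parts over $\F_p$ and
over $\Q$ have the same dimensions. By the deformation lemma and excision,
$$ R_j(\tau)=\bigoplus_{m\tau_i=\tau}H_{j+e_N}\big(S^1\times_{\Z_m}(V^-,V^-\setminus\{v\});\F\big). $$
Each pair fibres over a circle, and its Wang sequence gives (ii). If $p\nmid m$, the transfer identifies the summand
with $H_*(S^1)\otimes\Gamma_*^{\Z_m}$, on which $\Delta$ acts through the first factor. This gives (iii). \hb

\medskip

By Lemma 2.1, $X_*(t,N)$ either embeds in the relative homology of a window of length at most $c+1$, or is obtained
from a one-dimensional space by crossing such a window. So Lemma 2.2 (ii) yields a constant $\bar r$, independent of
$t$, $N$ and $\F$, such that
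\begin{equation}\label{2.2}
\dim X_*(t,N)\le\bar r,\qquad \sum_j(-1)^{j-n}\dim X_j(t,N)=1 .
\end{equation}
Let $r_p$ be the maximum of $\dim X_*(t,N)$ over all admissible pairs with $t$ regular, for $\F=\F_p$.

\medskip

{\bf Proposition 2.3.} {\it Let $\ell_1,T_*>0$. For every sufficiently large prime $p$ there are $N$ and an open
interval $G\subset(T_*,\pi N/\Lambda)$ of length $\ell_1$ such that, over $\F_p$,

{\rm (i)} $G$ contains no number $m\tau_i$ with $p\mid m$;

{\rm (ii)} for every regular $t\in G$, we have $\dim X_*(t,N)=r_p$ and $\Delta=0$ on $X_*(t,N)$.}

\medskip

{\bf Proof.} We use the following form of Smith's theorem (cf. Chapters III and VII of \cite{Bre}). If $\Z_p$ acts on
a compact manifold with boundary $Y$, then $\dim H_*(Y^{\Z_p};\F_p)\le\dim H_*(Y;\F_p)$. In the case of equality, the
spectral sequence of the Borel fibration over $B\Z_p$ degenerates at $E_2$.

The fixed set of $\Z_p$ in $Y(t,pN')$ is a copy of $Y(t/p,N')$. Choose $N_0$ and an interval $G_0$ of admissible
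regular values on which $\dim X_*(t,N_0)=r_p$. Let $k\ge1$ and $N=p^kN_0$, and let $t\in p^kG_0$ be regular. Then
$t/p,\dots,t/p^k$ are regular, and
$$ r_p\ge\dim X_*(t,N)\ge\dim X_*(t/p,N/p)\ge\dots\ge\dim X_*(t/p^k,N_0)=r_p . $$
So the Borel spectral sequence of the $\Z_p$-action on $Y(t,N)$ degenerates. This Borel fibration is pulled back from
that of the $S^1$-action. In the latter $d_2x=\pm u\otimes\Delta^*x$, where $u$ generates $H^2(BS^1;\F_p)$. Since $u$
has non-zero image in $H^2(B\Z_p;\F_p)$, we obtain $\Delta=0$.

For large $k$, the interval $p^kG_0$ lies beyond $T_*$ and contains an interval of length $(q+1)\ell_1$. If
$p\tau_*>(q+1)\ell_1$, the latter contains at most $q$ numbers $m\tau_i$ with $p\mid m$. One of the gaps left by them
contains the required $G$. \hb

\medskip

{\bf Lemma 2.4.} {\it Let $\tau$ be as in Lemma 2.2 {\rm (iii)}, and suppose that $\Delta=0$ on both
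$X_*(\tau^-,N)$ and $X_*(\tau^+,N)$. Then the numbers $b_j(t)=\dim X_j(t,N)$ satisfy
\begin{equation}\label{2.3}
b_j(\tau^+)=b_j(\tau^-)-C_{j+1}(\tau)+C_{j-1}(\tau),\qquad C_{j+1}(\tau)\le b_j(\tau^-).
\end{equation}}

{\bf Proof.} The maps in the exact sequence
$$ \cdots\to X_j(\tau^-,N)\to X_j(\tau^+,N)\xrightarrow{\ \pi\ }R_j(\tau)\xrightarrow{\ \partial\ }
X_{j-1}(\tau^-,N)\to\cdots $$
commute with $\Delta$ up to sign. Hence $\im\Delta\subset\ker\partial=\im\pi\subset\ker\Delta$ in $R_*(\tau)$. By
Lemma 2.2 (iii) these spaces are equal. So in degree $j$ the map $\pi$ has rank $C_{j-1}(\tau)$, and $\partial$ has
rank $C_j(\tau)$. \hb

\section{Common index jumps in every long interval}

Let $y$ be prime with Poincar\'e matrix $P$. For $0<\theta<2\pi$ write $S_\theta=S^-_P(e^{\sqrt{-1}\theta})$, which
vanishes unless $e^{\sqrt{-1}\theta}$ is an eigenvalue of $P$. Put $S=\sum_\theta S_\theta$. Long's iteration formula
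(Theorem 9.3.1 of \cite{Lon}) reads
\begin{equation}\label{3.1}
\mu(y^m)=m\big(\mu(y)+S_P^+(1)-S\big)+2\sum_\theta E\Big(\frac{m\theta}{2\pi}\Big)S_\theta-S_P^+(1)-S .
\end{equation}
We also use the iteration inequality of C. Liu and Y. Long (Theorem 10.1.2 of \cite{Lon}):
\begin{equation}\label{3.2}
m\hat i(y)-(n-1)\le\mu(y^m)\le\mu(y^m)+\nu(y^m)\le m\hat i(y)+(n-1).
\end{equation}
Let $\psi(x)=1-2\{x\}$ for $x\notin\Z$, and $\psi(x)=0$ for $x\in\Z$. This function is odd and $1$-periodic. By
(\ref{1.2}) and (\ref{3.1}),
\begin{equation}\label{3.3}
\mu_0(y^m)=m\hat i(y)+\sum_\theta S_\theta\,\psi\Big(\frac{m\theta}{2\pi}\Big),\qquad
\hat i(y)=\mu(y)+S^+_P(1)-S+\sum_\theta\frac\theta\pi S_\theta .
\end{equation}

The following is a version of the common index jump theorems of \cite{LoZ} and \cite{DLW}; see also \cite{GiG} and
\cite{CGG1}. We include the proof because we need the jumps to occur with bounded gaps. Write
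$\sg_i=\hat i(y_i)/\tau_i$.

\medskip

{\bf Theorem 3.1.} {\it For $l_0\in\N$ and $\ep>0$ there is $\ell_0>0$ with the following property. Every interval of
length $\ell_0$ in $(\ell_0,\infty)$ contains a number $T$ for which there are integers $K_i>l_0$ and even integers
$d_i$, $1\le i\le q$, such that
\begin{gather}
|K_i\tau_i-T|<\ep,\qquad |d_i-\sg_iT|<1/2,\label{3.4}\\
\mu_0(y_i^{K_i\pm l})=d_i\pm\mu_0(y_i^l),\qquad k_e(y_i^{K_i\pm l})=k_e(y_i^l)\qquad
\text{for }1\le l\le l_0,\ e\in\Z.\label{3.5}
\end{gather}}

{\bf Proof.} Consider the linear flow on a torus with coordinates $T/(D\tau_i)$ and $T\theta/(2\pi\tau_i)$, where
$1\le i\le q$ and $e^{\sqrt{-1}\theta}$ is an eigenvalue of $P_i$. Its return times to any neighbourhood of the origin
have bounded gaps. For a large return time $T$, let $K_i$ be the multiple of $D$ nearest to $T/\tau_i$. Write
$K_i\theta/(2\pi)=m_\theta+\delta_\theta$, where $m_\theta$ is the nearest integer. By shrinking the neighbourhood we
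make $K_i\tau_i-T$ and all $\delta_\theta$ as small as we wish. If $\theta/\pi\in\Q$, then $\delta_\theta=0$ by the
choice of $D$.

Put $d_i=K_i\hat i(y_i)-2\sum_\theta S_\theta\delta_\theta$. It is an even integer by the second formula in
(\ref{3.3}), since $K_i$ is even. For a small neighbourhood (\ref{3.4}) holds, and
$$ \psi\Big(\frac{(K_i\pm l)\theta}{2\pi}\Big)=\pm\psi\Big(\frac{l\theta}{2\pi}\Big)-2\delta_\theta,
\qquad 1\le l\le l_0 . $$
The first identity in (\ref{3.5}) now follows from (\ref{3.3}). The second follows from Lemma 2.2 (i), because
$\gcd(K_i\pm l,D)=\gcd(l,D)$. \hb

\section{Proofs of Theorems 1.2 and 1.3}

Let ${\cal S}$ be the finite set of slopes of visible iterates. Put $\bar\sg=\max_i|\sg_i|$ and
$\varrho=n+(c+1)\bar\sg$. Both proofs use the following construction, which depends on a large number $\ell$.

Put $l_0=E((\ell+2)/\tau_*)$. Choose $\ep>0$ so small that

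\smallskip

(a) $2\ep<\min\{1,\tau_*\}$ and $2\ep\bar\sg<1$;

(b) any two different numbers among the $l\tau_i$ with $l\le l_0$ differ by more than $2\ep$;

(c) if $\tau_i/\tau_k\in\Q$, every non-zero element of $\Z\tau_i+\Z\tau_k$ has modulus greater than $2\ep$.

\smallskip

\noindent Take $\ell_0$ from Theorem 3.1. Apply Proposition 2.3 with $\ell_1=\ell_0+2(\ell+c+3)$, a large $T_*$ to be
specified, and a large prime $p>\max\{p_0,l_0\}$. We obtain $N$, $G$ and a number $T$ as in Theorem 3.1 with
$[T-\ell-c-2,T+\ell+c+2]\subset G$. From now on $\F=\F_p$. The relations (\ref{2.3}) hold at every
$\tau\in\Spec\cap G$.

Put $T_\pm=T\pm\ep$, and choose regular numbers $t_+\in(T+\ell,T+\ell+1)$ and $t_-\in(T-\ell-1,T-\ell)$. By (a) and
(\ref{3.4}), the numbers $T_\pm$ are regular, and the iterates with period in $(T_-,T_+)$ are exactly the $y_i^{K_i}$.
Those with period in $(T_+,t_+)$ have the form $y_i^{K_i+l}$, and those with period in $(t_-,T_-)$ have the form
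$y_i^{K_i-l}$. In both cases $1\le l\le l_0$, and every $l$ with $l\tau_i\le\ell-1$ occurs.

Next we separate the slopes. Let $t\in[t_-,t_+]$ be regular and $b_j(t)\ne0$. By Lemma 2.1 (ii), $R_j(\tau)\ne0$ for
some $\tau\in(t-c-1,t)$. By Lemma 2.2 and (\ref{3.2}), there is $\sg\in{\cal S}$ with
\begin{equation}\label{4.1}
|j-\sg\tau|\le n,\qquad\text{and hence}\qquad |j-\sg t|\le\varrho .
\end{equation}
By (\ref{3.4}), the even integer $d_i$ depends only on $\sg_i$; denote it by $d_\sg$. Thus every degree in which $b_*$
or $C_*$ is non-zero on $[t_-,t_+]$ lies within $\varrho'=\varrho+1+\bar\sg(\ell+1)$ of some $d_\sg$. We take $T_*$ so
large that different $d_\sg$ are more than $2\varrho'+4$ apart. Put
$$ b^\sg_j(t)=b_{d_\sg+j}(t),\qquad C_j^\sg(\tau)=C_{d_\sg+j}(\tau)\qquad\text{for }|j|\le\varrho', $$
and let these numbers be zero for other $j$. Then $C^\sg$ receives contributions only from iterates of slope $\sg$,
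and (\ref{2.3}) holds for each $\sg$ separately. Moreover,
\begin{equation}\label{4.2}
b_j^\sg(t)\ne0\quad\Longrightarrow\quad|j-\sg(t-T)|\le\varrho+1 .
\end{equation}

Define
$$ F_j^\sg(t)=\sum_{k\ge0}b^\sg_{j-1-2k}(t),\qquad r_j^\sg=\sum_{k\in\Z}b^\sg_{j-1-2k}(t). $$
By (\ref{2.3}), the number $r^\sg_j$ does not depend on $t$, and at each $\tau\in\Spec\cap(t_-,t_+)$ we have
\begin{align}
F_j^\sg(\tau^-)-F_j^\sg(\tau^+)&=C_j^\sg(\tau),\label{4.3}\\
F^\sg_{j+2}(\tau^+)&\ge F_j^\sg(\tau^-).\label{4.4}
\end{align}

\medskip

{\bf Proof of Theorem 1.3.}

\medskip

{\bf Claim 1:} {\it Every $\sg\in{\cal S}$ is positive.}

\medskip

Suppose $\sg\le0$. By (\ref{2.3}), (\ref{4.2}) and (\ref{2.2}),
$$ 2\sum_{T_+<\tau<t_+}\sum_jC^\sg_j(\tau)=\sum_jj\,b_j^\sg(t_+)-\sum_jj\,b_j^\sg(T_+)\le2(\varrho+2)\bar r . $$
By (\ref{3.5}), there are therefore at most $(\varrho+2)\bar r$ visible iterates of slope $\sg$ and period at most
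$\ell-1$. This bound does not depend on $\ell$. But if $y^m$ is visible, so are all $y^{m+kD}$ by Lemma 2.2 (i). This
contradiction proves Claim 1.

\medskip

By Claim 1 and (\ref{3.2}), the numbers $M_j^\sg$ are finite. So are the reflected numbers
$$ \check M_j^\sg=\sum_{y^m\text{ of slope }\sg}k_{\mu_0(y^m)-j}(y^m). $$
Given an integer $j_0\ge n+1$, we now choose $\ell$ so that
\begin{equation}\label{4.5}
\sg(\ell-1)>j_0+\varrho+3n\qquad\text{for all }\sg\in{\cal S}.
\end{equation}

{\bf Claim 2:} {\it For $\sg\in{\cal S}$ we have $b_j^\sg(T_+)=0$ for $j>n$. For $j\le j_0$ we have
\begin{equation}\label{4.6}
F^\sg_j(T_+)=M_j^\sg,\qquad F^\sg_{-j}(T_-)=r_j^\sg-\check M_j^\sg .
\end{equation}}

Since $\sg>0$, the first inequality in (\ref{4.1}) shows that a class of slope $\sg$ at time $T_+$ has degree at most
$\sg(T+\ep)+n<d_\sg+n+1$. This is the first assertion.

Let $j\le j_0$. An iterate which contributes to $M_j^\sg$ or to $\check M^\sg_j$ has mean index at most $j_0+3n$, by
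(\ref{3.2}) and $\nu\le2n-2$. By (\ref{4.5}) its period is at most $\ell-1$. By (\ref{3.5}), the number $k_e(y_i^l)$
is contributed by $y_i^{K_i+l}$ in degree $d_\sg+\mu_0(y_i^l)+e$, and by $y_i^{K_i-l}$ in degree
$d_\sg-\mu_0(y_i^l)+e$. Hence
$$ \sum_{T_+<\tau<t_+}C_j^\sg(\tau)=M_j^\sg,\qquad\sum_{t_-<\tau<T_-}C_{-j}^\sg(\tau)=\check M_j^\sg . $$
On the other hand, (\ref{4.2}) and (\ref{4.5}) give $F_j^\sg(t_+)=0$ and $F^\sg_{-j}(t_-)=r_j^\sg$. Summing
(\ref{4.3}) over the two intervals proves Claim 2.

\medskip

By Claim 2, for $j+2\le j_0$,
$$ M^\sg_{j+2}-M^\sg_j=b^\sg_{j+1}(T_+)\ge0, $$
and the right side vanishes when $j\ge n$. As $j_0$ is arbitrary, (\ref{1.4}) follows. Claim 2 also shows that
$M_{n+1}$ counts all classes of $X_*(T_+,N)$ whose degree has the parity of $n$, and that $M_n$ counts all the others.
Here we use that every $d_\sg$ is even. So $M_{n+1}-M_n=1$ by (\ref{2.2}). \hb

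\medskip

{\bf Proof of Theorem 1.2.} Make the above construction with $j_0=h+n+2$. For $\sg\in{\cal S}$, let $q_\sg$ be the
number of different values among the $K_i\tau_i$ with $\sg_i=\sg$. By (c) and (\ref{3.4}), commensurable periods give
the same value. So there are $q_\sg$ prime closed characteristics of slope $\sg>0$ with pairwise incommensurable
periods. At most one of them has rational mean index, while a hyperbolic closed characteristic has integer mean index
by (\ref{3.3}). It therefore suffices to prove that
\begin{equation}\label{4.7}
q_\sg\ge\min\{h+1,n\}\qquad\text{for some }\sg\in{\cal S}.
\end{equation}

If $k_e(y^m)\ne0$, then $\mu_0(y^m)+e$ lies in the index interval, and $\mu_0(y^m)-e$ lies in $I(y^m)$. Hence
$M_h^\sg=0$ under either hypothesis of the theorem, and $\check M_h^\sg=0$ if $\Sg$ omits $h$. We distinguish two cases.

\medskip

{\bf Case 1.} {\it $r_h^\sg>0$ for some $\sg\in{\cal S}$.}

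\medskip

If $h\ge n$, Claim 2 would give $r_h^\sg=F_h^\sg(T_+)=M_h^\sg=0$. So $h<n$, and $\Sg$ omits $h$. By (\ref{4.6}),
$$ F^\sg_{-h}(T_-)=r_h^\sg>0,\qquad F_h^\sg(T_+)=0 . $$
Between $T_-$ and $T_+$, the functions $F_j^\sg$ can change only at the $q_\sg$ levels $K_i\tau_i$ of slope $\sg$.
Applying (\ref{4.4}) at each of these levels gives
$$ F^\sg_{-h+2q_\sg}(T_+)\ge F^\sg_{-h}(T_-)>0=F^\sg_h(T_+). $$
Since $F_j^\sg\le F^\sg_{j+2}$, it follows that $-h+2q_\sg>h$. Thus $q_\sg\ge h+1$.

\medskip

{\bf Case 2.} {\it $r_h^\sg=0$ for all $\sg\in{\cal S}$.}

\medskip

All classes of $X_*(T_+,N)$ then have degrees of the parity of $h$. By (\ref{2.2}) and Proposition 2.3,
$$ h\equiv n\pmod 2,\qquad r_p=1 . $$
By the definition of $r_p$ and by (\ref{2.2}), $X_*(t,N)$ is one-dimensional for every admissible regular $t$. In
particular $\Delta=0$ on it. Since $p>l_0$, Lemma 2.4 now applies also at all levels $\tau\le\ell-1$. It says that
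each level carries at most one visible iterate. The critical module of that iterate is one-dimensional and lies one
degree above the class present before the crossing. The crossing raises the degree of this class by two.

Let $z_1,\dots,z_\kappa$ be the visible iterates of period at most $\ell-1$, in order of increasing period. Let
$\alpha_k$ be the unique $e$ with $k_e(z_k)\ne0$. Starting from Lemma 2.1 (i), we get
\begin{equation}\label{4.8}
\mu_0(z_k)+\alpha_k=n-1+2k,\qquad1\le k\le\kappa .
\end{equation}
Every iterate which contributes to $M_j$ with $j\le j_0$ is among the $z_k$. So $M_j=0$ for $j\le n$. By Theorem 1.3,
$M_j>0$ for $j=n+1,n+3,\dots$, and hence $n-1+2\kappa\ge j_0-1>h$.

Let $\sg$ be the slope to which the unique class on $[t_-,t_+]$ belongs. By Claim 2, its degree at $T_+$ is $d_\sg+n$.
Let $w\le q_\sg$ be the number of levels in $(T_-,T_+)$ at which this degree rises. The degree at $T_-$ is then
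$d_\sg+n-2w$. If $z_k=y_i^l$, put $z_k'=y_i^{K_i-l}$. By (b), (\ref{3.4}) and (\ref{3.5}), the first $\kappa$ visible
iterates met on going down from $T_-$ are $z_1',\dots,z'_\kappa$, in this order. So (\ref{2.3}) and (\ref{3.5}) give
\begin{equation}\label{4.9}
-\mu_0(z_k)+\alpha_k=n-2w+1-2k,\qquad 1\le k\le\kappa .
\end{equation}
From (\ref{4.8}) and (\ref{4.9}),
$$ \alpha_k=n-w,\qquad\mu_0(z_k)=w-1+2k . $$

If $w\ge n$, then (\ref{4.7}) holds. Suppose $w<n$. The index interval of $z_k$ contains $[w-1+2k,\,n-1+2k]$, and
these intervals cover all integers from $w+1$ to $n-1+2\kappa$. Hence $h\le w<n$. Therefore $\Sg$ omits $h$, and
$h\le n-2$ by parity. The symmetric interval $I(z_k)$ contains $[2w-n-1+2k,\,n-1+2k]$, and these intervals cover all
integers from $2w-n+1$ to $n-1+2\kappa$. So $h\le2w-n$, and
$$ q_\sg\ge w\ge\frac{n+h}{2}\ge h+1 . $$
This establishes (\ref{4.7}) in both cases and proves Theorem 1.2. \hb

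\end{document}
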